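# Return to equilibrium of a floating body: sharp decay, dispersion, and John's uniqueness problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of F. John's linear model of a body floating in two-dimensional deep water. The body may be fixed or free, and no symmetry or non-trapping condition is imposed on its shape. There are only finitely many trapped modes. The rest of the motion obeys the same dispersive estimate as in open water, and we find its sharp local decay rate and its leading term. In particular, Ursell's $t^{-2}$ law for the half-immersed circle holds for general hulls. We also decide, in deep water of dimension two or three, whether the high-frequency restriction in John's 1950 uniqueness theorem is necessary. It can be removed for motions in which the body does not tilt. It cannot be removed in general: there are smooth, strictly convex, stably floating bodies that satisfy John's condition and roll forever.

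## 1. Introduction

### 1.1 The model

Gravity and the density of water equal 1, and $y$ points upward. At rest, a rigid body has bounded immersed part $B\subset\{y<0\}$, wetted surface $\Gamma$ and waterplane $D\subset\{y=0\}$. The water fills the connected Lipschitz domain $\Omega=\{y<0\}\setminus\overline B$, with outward normal $n$ and free surface $F=\{y=0\}\setminus\overline D$. The mass of the body is $m=|B|$. Its centre of mass $G$ and the centroid of $B$ lie on one vertical line, at heights $y_G$ and $y_B$.

A rigid velocity $V\in\mathbb R^d$ has velocity field $\mathbf v_V$ and kinetic energy $\frac12MV\cdot V$. Let $\varpi_V$ be its angular velocity about horizontal axes. Define $N$ and the symmetric matrix $K$ by
$$N\phi\cdot V=\int_\Gamma\phi\,\mathbf v_V\cdot n,\qquad KV\cdot V=\int_D(\mathbf v_V\cdot e_y)^2+m(y_B-y_G)|\varpi_V|^2 .$$
We assume *stability*: $K\ge0$, and $\ker K$ consists of the horizontal motions. John's equations [J, LP] for the potential $\phi$, the surface elevation $\zeta$ and the displacement $X$, with $V=\dot X$, are
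$$\begin{gathered}\Delta\phi=0\ \text{in }\Omega,\qquad \partial_n\phi=\mathbf v_V\cdot n\ \text{on }\Gamma,\\ \zeta_t=\phi_y,\quad\phi_t=-\zeta\ \text{on }F,\qquad \tfrac{d}{dt}(MV+N\phi)=-KX.\end{gathered}\tag{1.1}$$
Restricting $V$ to a subspace gives the fixed body ($d=0$), the heaving body (vertical translations) and the translating body. Theorems 1 and 2 cover these cases as well as the free body.

A *trapped mode* of frequency $\sqrt\lambda>0$ is a pair $(\phi,V)\ne0$ with $\nabla\phi\in L^2(\Omega)$ and $\phi|_F\in L^2(F)$ that satisfies the first line of (1.1) and
$$\phi_y=\lambda\phi\ \text{on }F,\qquad \lambda(MV+N\phi)=KV.\tag{1.2}$$
*John's condition* says that $B$ lies vertically beneath $\overline D$ and that $F$ has no bounded component.

Except in Theorem 4(a),(c), the dimension is two and we make only the following assumption.

**Hull assumption.** $D=(-a,a)$, and $\Gamma$ is a Lipschitz arc in $\{y<0\}$ joining the points $(\pm a,0)$. Near these points it is $C^1$ up to the endpoint and transversal to $\{y=0\}$.

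For the free body, $X=(X_1,X_2,X_3)$ consists of sway, heave and roll about $G$. Then
$$M=\operatorname{diag}(m,m,I),\qquad KX\cdot X=2a(X_2-x_GX_3)^2+\mu X_3^2,\qquad \mu=\tfrac23a^3+m(y_B-y_G)>0 .$$
The divergence theorem gives
$$\int_\Gamma\eta\,\mathbf v_V\cdot n=\int_D\eta\,\mathbf v_V\cdot e_y-\int_B\mathbf v_V\cdot\nabla\eta ,\tag{1.3}$$
and hence
$$N1=Ke_2,\qquad Nx=-Me_1+\mu e_3,\qquad Ny=-Me_2.\tag{1.4}$$

### 1.2 Previous results

*Decay.* For a fixed body whose hull is a graph, Maity, Ocqueteau and Tucsnak [MOT] prove local energy decay. For compactly supported data in $H^1\times H^{1/2}$ their rate is $t^{-\delta}$ for every $\delta<1/16$. With unlimited regularity they reach every $\delta<2/19$. Weber [We] had obtained $t^{-1}$ away from the body, for a special class of symmetric bodies and data. Eigenfunction expansions were constructed in [Be, HL].

*Return to equilibrium.* Ursell [U2] found that a half-immersed circular cylinder released from height $h$ has displacement asymptotic to $-4ah/(\pi t^2)$. Crapper [C] supplied the high-frequency estimate needed for that shape. For general hulls the law was expected from formal long-wave expansions [KL]. Well-posedness of (1.1) with corners, in finite depth, is due to Lannes and Paulsen [LP].

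*Uniqueness.* Under his condition, John [J] excluded trapped modes at all frequencies for a fixed body, but only at high frequencies for a free body. The later versions [KM, K], which include deep water, retain a frequency restriction. The trapped modes of freely floating bodies previously known to me [MM, KM] all enclose part of the free surface, so they violate John's condition. The numerical example of [EP] is a tethered submerged cylinder.

### 1.3 The operator

Let $P=MV+N\phi$ be the impulse. Its component in $\ker K$ is conserved, and we take it to be zero. This holds for a release from rest. In general it is achieved by subtracting a uniform drift (§4.3).

Let $\widetilde{\mathcal W}$ be the space of complex pairs $u=(\phi,P)$ with $\nabla\phi\in L^2(\Omega)$ and $P\in\operatorname{Ran}K$. Put $\psi=\phi|_F$ and $V(u)=M^{-1}(P-N\phi)$. Define the *bilinear* forms
$$q(u,u')=\int_\Omega\nabla\phi\cdot\nabla\phi'+MV(u)\cdot V(u'),\qquad\langle u,u'\rangle=\int_F\psi\psi'+K^{-1}P\cdot P' ,$$
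and write $q[u]=q(u,\bar u)$. The null space of $q$ is spanned by
$$e=(1,N1).$$

Let $\mathcal H=L^2(F)\oplus\operatorname{Ran}K$, with $\|u\|^2=\langle u,\bar u\rangle$. Let $\mathcal W=\{u\in\widetilde{\mathcal W}:\psi\in L^2(F)\}$, and let $\mathcal W_0$ be its subspace where $\psi=0$ and $P=0$. The $q$-orthogonal complement $\mathcal V$ of $\mathcal W_0$ in $\mathcal W$ consists of the weak solutions of the first line of (1.1).

The map $u\mapsto(\psi,P)$ identifies $\mathcal V$ with a dense subspace of $\mathcal H$ on which $q$ is closed. Let $A\ge0$ be the associated self-adjoint operator. It is injective because $e\notin\mathcal H$. By Green's formula, (1.1) becomes
$$\ddot u+Au=0,\qquad \dot u=-(\zeta,KX),\qquad (u,\dot u)|_{t=0}=(u_0,u_1)\in\mathcal V\times\mathcal H .$$
The eigenvectors of $A$ are the trapped modes. Let $\Pi$ be the orthogonal projection onto their orthogonal complement.

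Let $\Omega_R$ and $F_R$ be the parts of $\Omega$ and $F$ in a disc of radius $R$, centred at $0$ and containing $\overline B$. Put $\mathcal X_R=H^1(\Omega_R)\times\operatorname{Ran}K$. The local energy is
$$\mathcal E_R=\tfrac12\Big(\int_{\Omega_R}|\nabla\phi|^2+\int_{F_R}|\zeta|^2+MV\cdot\overline V+KX\cdot\overline X\Big).$$

### 1.4 Results

**Theorem 1 (spectrum and dispersion).** *The trapped modes span a finite-dimensional space, and $A$ is absolutely continuous on $\Pi\mathcal H$. For $\varphi\in C_c^\infty(0,\infty)$, uniformly in $k>0$,*
$$\|e^{it\sqrt A}\varphi(A/k)\Pi\|_{L^1(F)\to L^\infty(F)}\le Ck^{3/4}|t|^{-1/2},\qquad \|e^{it\sqrt A}\varphi(A/k)\Pi f\|_{L^4(\mathbb R;L^\infty(F))}\le Ck^{3/8}\|f\| .$$

**Theorem 2 (sharp local decay).** *Let $s\ge0$, and let the surface components of $u_0,u_1$ be supported in $F_R$. Put*
$$\mathcal N_s=\|(1+A)^{\frac{s+1}2}u_0\|+\|(1+A)^{\frac s2}u_1\|,\qquad \Theta(t)=\frac2\pi\Big(\frac{\langle u_1,e\rangle}t-\frac{\langle u_0,e\rangle}{t^2}\Big).$$
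*Then, for $t\ge2$,*
$$\begin{aligned}\|\Pi u(t)-\Theta(t)e\|_{\mathcal X_R}&\le C\mathcal N_s\,(t^{-3}\log t+t^{-s}),\\ \|\Pi\dot u(t)-\Theta'(t)e\|_{L^2(F_R)\times\mathbb C^d}&\le C\mathcal N_s\,(t^{-4}\log t+t^{-s}).\end{aligned}$$
*Hence the local energy of $\Pi u$ satisfies*
$$\mathcal E_R(t)\le C\mathcal N_s^2\,t^{-2\min(s,2)} .$$
*This rate cannot be improved for $s\le1$. If $\mathcal N_2<\infty$, then*
$$t^4\mathcal E_R(t)\longrightarrow\frac2{\pi^2}\,|\langle u_1,e\rangle|^2\,\big(|F_R|+K^{-1}N1\cdot N1\big).$$

The number $-\langle u_1,e\rangle$ is the initial excess volume of water.

In the setting of [MOT] we have $\Pi=1$, and $s=1$ is the class $H^1\times H^{1/2}$ [MOT, §5]. Their exponents $1/16$ and $2/19$ therefore become the optimal values $2$ and $4$.

**Theorem 3 (return to equilibrium).** *Consider a free body without trapped modes.*

*(a) For all data in $\mathcal V\times\mathcal H$, $V(t)\to0$ and $X(t)\to(X_\infty,0,0)$, with $X_\infty$ given by (4.2).*

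*(b) Suppose $\zeta=\psi=0$ at $t=0$, and let $h=X_2(0)-x_GX_3(0)$. Then*
$$X_2(t)=-\frac{4ah}{\pi t^2}-\frac{4P_2(0)}{\pi t^3}+O(t^{-4}\log t),\qquad X_3(t)=O(t^{-4}\log t).$$

*Part (b) also holds for heaving and translating bodies. If there are trapped modes, it holds after subtracting finitely many undamped harmonic oscillations.*

**Theorem 4 (John's problem).**

*(a) In dimension 2 or 3, under John's condition, there is no trapped mode with $\varpi_V=0$, at any frequency.*

*(b) In dimension 2, fix a hull satisfying John's condition and a stable position of $G$. For each $I_0>0$, only finitely many moments of inertia $I\ge I_0$ give a free body with a trapped mode.*

*(c) In dimension 2 or 3, for every $\lambda>0$, there is a smooth strictly convex body of smooth positive density that floats freely and stably, satisfies John's condition, and has a trapped mode of frequency $\sqrt\lambda$.*

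Thus, under John's condition, a heaving body always obeys Ursell's law. A free body obeys it unless $I$ lies in a discrete set, and that set can be nonempty. The examples in (c) have most of their mass near $G$.

The main tool is complex scaling [AC]. It has been used for water waves in numerical work [BFP]. Here we scale only in two thin sectors with vertices at the contact points. The hull is never deformed, and the estimates are uniform in the frequency.

## 2. Complex scaling at the contact points

### 2.1 Preliminaries

Let $F_\pm=\{\pm x>a,\ y=0\}$. At $(\pm a,0)$ use the coordinates
$$\xi=\pm x-a=r\cos\vartheta,\qquad y=-r\sin\vartheta,\qquad \sigma=\log r,$$
and let $S_\pm(\gamma)=\{0<\vartheta<\gamma\}$. Fix $\alpha<\pi/10$ such that $S_\pm(5\alpha)\subset\Omega$. Set
$$\Omega_0=\Omega\setminus\overline{S_+(\alpha)\cup S_-(\alpha)} .$$
Let $\mathcal Y$ be the Hilbert space of restrictions $(\phi|_{\Omega_0},P)$ of elements of $\mathcal W$, with the quotient norm. Then $\mathcal Y'\subset\mathcal W'$. Write
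$$\|u\|_\lambda^2=q[u]+|\lambda|\,\|u\|^2,\qquad L(\lambda)=\log(2+1/|\lambda|).$$

Let $[\phi]_\rho$ be the larger of the root mean squares of $\phi$ over the two sets $\mathcal A_\rho=\{\rho<r<4\rho,\ \alpha<\vartheta<4\alpha\}$. Then
$$[\phi]_\rho\le CL(\lambda\rho)^{1/2}\|u\|_\lambda,\qquad\|u\|_{\mathcal X_R}\le C_RL(\lambda)^{1/2}\|u\|_\lambda .\tag{2.1}$$
For $\rho\ge1/|\lambda|$, the first bound is the scaled Poincaré inequality with a trace term on $F$. For smaller $\rho$, note that the means over $\mathcal A_\rho$ and $\mathcal A_{2\rho}$ differ by at most $C\|\nabla\phi\|_{L^2(\mathcal A_\rho\cup\mathcal A_{2\rho})}$, and sum by Cauchy–Schwarz. The second bound follows from the case $\rho=1$ and from $P=MV+N\phi$.

The quotient $\dot{\mathcal W}=\widetilde{\mathcal W}/\mathbb Ce$ is a Hilbert space for $q$. It splits orthogonally as $\mathcal W_0\oplus\dot{\mathcal V}$. Truncation of $\phi$ followed by a logarithmic cutoff, as in [MOT, §2], shows that compactly supported elements are dense in both $\mathcal W$ and $\dot{\mathcal W}$. In particular, $\mathcal V$ is dense in $\dot{\mathcal V}$.

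For $\lambda\notin[0,\infty)$, the form $b_\lambda=q-\lambda\langle\cdot,\cdot\rangle$ has an inverse $\mathcal R(\lambda):\mathcal W'\to\mathcal W$. The element $\mathcal R(\lambda)f$ is the sum of $(A-\lambda)^{-1}(f|_{\mathcal V})$ and an element of $\mathcal W_0$ independent of $\lambda$.

### 2.2 The scaled form

For real $\theta$, define $U_\theta$ by replacing $\phi(\sigma,\vartheta)$ with $\phi(\sigma-\theta(1-\vartheta/\alpha),\vartheta)$ in $S_\pm(\alpha)$. It leaves $\phi|_{\Omega_0}$ and $P$ unchanged. We have
$$b_\lambda(U_\theta u,U_\theta u')=b_{\lambda,\theta}(u,u'):=q_\theta(u,u')-\lambda e^\theta\int_F\psi\psi'-\lambda K^{-1}P\cdot P' .$$
Here $q_\theta$ is obtained from $q$ by replacing $\partial_\vartheta$ with $\partial_\vartheta+(\theta/\alpha)\partial_\sigma$ in $S_\pm(\alpha)$. It is a polynomial in $\theta$, and it is coercive on $\dot{\mathcal W}$ for small complex $\theta$.

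For such $\theta$ and $v\in\dot{\mathcal V}$, define $T_\theta v\in\mathcal W_0$ by $q_\theta(v+T_\theta v,\mathcal W_0)=0$. Put
$$Q_\theta(v,v')=q_\theta(v+T_\theta v,\,v'+T_\theta v').$$
This form is holomorphic in $\theta$, and $Q_0=q$.

**Lemma 5.** *For small complex $\theta$, the form $Q_\theta-q$ is compact on $\dot{\mathcal V}$.*

*Proof.* By the identity theorem modulo compact operators, it suffices to treat small real $\theta$. Then $Q_\theta[v]=q[D_\theta v]$, where $D_\theta v$ is the element of least energy with data $(\psi(e^{-\theta}r),P)$. The operator $D_\theta$ is bounded, with inverse $D_{-\theta}$.

We first construct a $C^1$ diffeomorphism $H$ of the plane that preserves $\Omega$, acts as $r\mapsto e^{-\theta}r$ on $F_\pm$, and has $DH=e^{-\theta}\mathrm{Id}$ on $\overline F$ and at infinity.

Near a contact point, write $\Gamma$ as a graph $s_2=\gamma(s_1)$, $s_1\ge0$, over its tangent. Let $\kappa$ be a cutoff with small support, equal to 1 near $0$. For $s_1>0$, subtract $\gamma(s_1)\kappa(s_2/s_1)\kappa(s_1/\epsilon)$ from $s_2$. Doing this at both points, with $\epsilon$ small, gives a $C^1$ diffeomorphism $\Xi$. It fixes $F$, has $D\Xi=\mathrm{Id}$ on $\overline F$, and straightens the ends of $\Gamma$.

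Write $z=x+iy$. By a partition of unity, choose a smooth vector field $Y$ such that:

- $Y=z\mp a$ near $\overline{F_\pm}$;
- $DY\to\mathrm{Id}$ at infinity;
- on $\Xi\Gamma$, the field $Y$ is tangent and supported in the straight ends.

For small $\theta$, the map $H=\Xi^{-1}\circ(\mathrm{Id}+(e^{-\theta}-1)Y)\circ\Xi$ has the required properties.

Now let $v_n\rightharpoonup0$ in $\dot{\mathcal V}$. Choose representatives with $\phi_n\to0$ in $L^2_{\rm loc}(\overline\Omega)$ and in $L^2(\Gamma)$. Then $P_n\to0$. Test $q(v_n,\cdot)$ with $(\kappa^2\bar\phi_n,0)\in\mathcal W_0$, where the cutoff $\kappa$ vanishes near $\overline F$. This shows that $\nabla\phi_n\to0$ in $L^2$ on compact subsets of $\overline\Omega\setminus\overline F$.

The Dirichlet integral is conformally invariant, and $DH$ is arbitrarily close to a conformal matrix outside such compact sets. Hence
$$q[D_\theta v_n]\le q[(\phi_n\circ H,P_n)]=q[v_n]+o(1).$$
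The same argument applied to $-\theta$ and $D_\theta v_n$ gives the reverse inequality. A bounded Hermitian form that tends to zero on every weakly null sequence is compact. ∎

Fix a small $\tau>0$.

**Proposition 6.** *There are a sector $\Sigma=\{|\arg\lambda|<\delta\}$, with $\delta\le\alpha/2$, and a finite set $Z\subset(0,\infty)$ with the following properties.*

1. *The inverse $\mathcal R_\tau(\lambda)$ of $b_{\lambda,i\tau}$ is holomorphic in $\Sigma\setminus Z$. At $Z$ it has poles with finite-rank principal parts.*
2. *Outside any neighbourhood of $Z$, it is uniformly bounded for the norm $\|\cdot\|_\lambda$ and its dual norm.*
3. *If $f\in\mathcal Y'$ and $\operatorname{Im}\lambda>0$, then $\mathcal R_\tau(\lambda)f=\mathcal R(\lambda)f$ in $\mathcal Y$.*

*Proof.* Let $\theta=i\tau$ and $-\tau/2<\arg\lambda<\pi$. The substitution $w+v\mapsto w+T_\theta v+v$ on $\mathcal W_0\oplus\mathcal V$ and its inverse are bounded for $\|\cdot\|_\lambda$, uniformly in $\lambda$. It splits $b_{\lambda,\theta}$ into the coercive form $q_\theta$ on $\mathcal W_0$ and the form
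$$B_\lambda(v,v')=Q_\theta(v,v')-\lambda e^{i\tau}\int_F\psi\psi'-\lambda K^{-1}P\cdot P'$$
on $\mathcal V$. By Lemma 5, $B_\lambda$ is a compact perturbation of the invertible form $q-\lambda e^{i\tau}\langle\cdot,\cdot\rangle$. It is therefore Fredholm of index zero.

We claim that $B_\lambda$ is uniformly bounded below for small and for large $|\lambda|$. Otherwise there are $v_n$ with $\|v_n\|_{\lambda_n}=1$ and $B_{\lambda_n}(v_n,\cdot)\to0$ in the dual norms, where $|\lambda_n|$ tends to $\infty$ or to $0$. In both cases we show that
$$v_n\rightharpoonup0\ \text{in }\dot{\mathcal V},\qquad|\lambda_n||P_n|^2\to0.\tag{2.2}$$

If $|\lambda_n|\to\infty$, then $v_n$ is bounded in $\mathcal V$ and tends to zero in $\mathcal H$. This gives the first assertion. For the second, test with the element of $\mathcal V$ with data $(0,\bar P_n)$. Its $\lambda_n$-norm is bounded and its $q$-norm tends to zero.

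If $\lambda_n\to0$, the second assertion follows from (2.1). Also $Q_\theta(v_n,v')\to0$ for every $v'\in\mathcal V$. Since $\mathcal V$ is dense in $\dot{\mathcal V}$ and $Q_\theta$ is coercive, the first assertion follows.

By (2.2) and Lemma 5, testing with $\bar v_n$ gives
$$q[v_n]-\lambda_ne^{i\tau}\|\psi_n\|_{L^2}^2\to0 .$$
Since $\arg(\lambda_ne^{i\tau})\in(\tau/2,\pi+\tau)$, both terms tend to zero. This contradicts the normalization and proves the claim.

The analytic Fredholm theorem now shows that $\mathcal R_\tau$ is meromorphic with finite-rank principal parts. It has finitely many poles in $|\arg\lambda|\le\tau/4$. Choose $\delta$ so that those in $|\arg\lambda|\le\delta$ are real. This proves 1 and 2.

If $3\pi/4<\arg\lambda<\pi$, then $b_{\lambda,\theta}$ is coercive for all $|\theta|\le2\tau$. The restriction of $b_{\lambda,\theta}^{-1}f$ to $\mathcal Y$ is holomorphic in $\theta$. It is constant for real $\theta$, because $f\circ U_\theta=f$. So 3 holds for these $\lambda$, and then in the upper half-plane by analytic continuation. ∎

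## 3. Scattering states

### 3.1 Construction and spectral measure

Let $\chi(\vartheta)$ be smooth, equal to 1 for $\vartheta\le3\alpha$ and to 0 for $\vartheta\ge4\alpha$. For $j=\pm$ and $k\in\Sigma$, define on $S_j(4\alpha)$
$$g_{j,k}=\chi(\vartheta)e^{ky}\sin k\xi,\qquad h_{j,k}=\Delta g_{j,k},$$
and extend both by zero. We identify $g_{j,k}$ with the pair $(g_{j,k},0)$.

The function $(1-\chi(4\vartheta))g_{j,k}$ is holomorphic in $k$ and bounded in $\mathcal W_0$, by scaling. It agrees with $g_{j,k}$ in $\Omega_0$. So $f(g_{j,k})$ is defined for $f\in\mathcal Y'$, and it is bounded by a constant times the dual $\lambda$-norm of $f$, for every $\lambda$.

The function $h_{j,k}$ is supported in $3\alpha\le\vartheta\le4\alpha$ and satisfies $|h_{j,k}|\le C|k|r^{-1}e^{-c|k|r}$. It defines an element of $\mathcal Y'$ by $h_{j,k}(u)=\int h_{j,k}\phi$. Summing over dyadic annuli and using (2.1) gives
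$$|h_{j,k}(u)|\le C\sup_\rho\,[\phi]_\rho,\qquad|h_{j,k}(u)|\le CL(\lambda/k)^{1/2}\|u\|_\lambda.\tag{3.1}$$

For $\lambda\in\Sigma$ with $\operatorname{Im}\lambda>0$, define the scattering states
$$E_j(\lambda)=-2i\big(g_{j,\lambda}+\mathcal R(\lambda)h_{j,\lambda}\big).$$
They satisfy $b_\lambda(E_j,u')=0$ for compactly supported $u'$. By Proposition 6 they continue meromorphically to $\Sigma$ as elements of $\mathcal Y$.

Let $f\in\mathcal Y'$ and $\operatorname{Im}\lambda>0$, and let $\psi_l$ be the trace of $\mathcal R(\lambda)f$ on $F_l$. Then, for almost every $k>0$,
$$(k-\lambda)\int_0^\infty\psi_l(\xi)\sin k\xi\,d\xi=c_l(k,\lambda):=f(g_{l,k})+h_{l,k}(\mathcal R(\lambda)f).\tag{3.2}$$
To see this, test the equation with $\eta=\int\gamma(k)g_{l,k}\,dk$, where $\gamma\in C_c^\infty(0,\infty)$. This function is Lipschitz, decays rapidly, and vanishes on $\Gamma$. Green's formula gives $b_\lambda(u,(\eta,0))=\int_F\psi(\eta_y-\lambda\eta)-\int_\Omega\phi\Delta\eta$, which yields (3.2).

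**Proposition 7.** *The eigenvectors of $A$ span a finite-dimensional space, and $A$ is absolutely continuous on $\Pi\mathcal H$. The $\mathcal Y$-valued functions $E_j$ have no poles in $\Sigma$. For $f\in\mathcal Y'$, regarded as an element of $\mathcal V'$, the spectral measure of $\Pi f$ is*
$$\frac1{2\pi}\sum_{j}|f(E_j(\lambda))|^2\,d\lambda.\tag{3.3}$$

*Proof.* Let $P$ be the body component of $\mathcal R(\lambda+i\epsilon)f$. By (3.2) and Plancherel's theorem for the sine transform,
$$\frac\epsilon\pi\|(A-\lambda-i\epsilon)^{-1}f\|^2=\frac2\pi\sum_l\int_0^\infty\frac{\epsilon\,|c_l(k,\lambda+i\epsilon)|^2}{\pi((k-\lambda)^2+\epsilon^2)}\,dk+\frac\epsilon\pi K^{-1}P\cdot\bar P .$$
The left side is the Poisson integral of the spectral measure of $f$. By Proposition 6 and (3.1), $P$ and $c_l$ are continuous up to $\lambda\in(0,\infty)\setminus Z$, and $c_l$ grows at most logarithmically in $k$. So the right side converges locally uniformly to $\frac2\pi\sum_l|c_l(\lambda,\lambda)|^2$. By symmetry of $b_{\lambda,i\tau}$, we have $c_l(\lambda,\lambda)=\frac i2f(E_l(\lambda))$. This proves (3.3) off $Z$.

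The space $\mathcal Y'$ is dense in $\mathcal V'$, since a harmonic function that vanishes in $\Omega_0$ vanishes in $\Omega$. Hence the singular spectrum consists of eigenvalues in $Z$. Tested against $\mathcal Y'$, each eigenprojection is, up to sign, the residue of $\mathcal R_\tau$. It therefore has finite rank.

Finally, (3.3) is locally integrable. So $f(E_j)$ has no real pole, for any $f\in\mathcal Y'$. ∎

### 3.2 Uniform bounds

Fix $0<\lambda_*\le1$ with $Z\subset(3\lambda_*,\infty)$. Let $\Sigma'=\{|\arg\lambda|<\delta/2\}$. Call $|\lambda|>\lambda_*$ the *high* region and $|\lambda|<2\lambda_*$ the *low* region.

**Proposition 8.** *For every $R$, the states $E_j$ extend holomorphically to $\Sigma'$ with values in $\mathcal X_R$. They have the following properties.*

1. *In each region, the trace of $E_j$ on $F_l$ equals $\delta_{jl}e^{-i\lambda\xi}+S(\lambda)e^{i\lambda\xi}+w(\lambda,\xi)$, where $S$ and $w$ are holomorphic in $\lambda$ and bounded uniformly in $\lambda$ and $\xi$.*
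2. *The component $P(E_j)$ is bounded, and $\|E_j\|_{\mathcal X_R}\le C(1+|\lambda|)e^{2R|\operatorname{Im}\lambda|}$.*
3. *In the low region, $\|E_j-e\|_{\mathcal X_R}\le C|\lambda|L(\lambda)$.*

*Proof.* **Step 1: the sources.** For $\operatorname{Im}\lambda>0$ we write $E_j=E^0+\mathcal R(\lambda)f$ with $f\in\mathcal Y'$.

In the high region take $E^0=-2ig_{j,\lambda}$ and $f=-2ih_{j,\lambda}$, and put $\beta=1$.

In the low region use the plane wave $p_j=e^{\lambda y-i\lambda(jx-a)}$. For $E^0=(p_j,P^0)$ and $V^0=V(E^0)$, Green's formula gives
$$b_\lambda(E^0,u')=\int_\Gamma(\nabla p_j-\mathbf v_{V^0})\cdot n\,\phi'+(V^0-\lambda K^{-1}P^0)\cdot P'=:-f(u').\tag{3.4}$$
If $\operatorname{Im}\lambda>0$, then $p_j+2ig_{j,\lambda}$ decays exponentially in $\Omega$. So $E_j-E^0\in\mathcal W$, and $E_j=E^0+\mathcal R(\lambda)f$ by uniqueness. Choose $P^0=N1$. Then $f=O(\lambda)$ in $\mathcal X_R'$. Put $\beta=|\lambda|L(\lambda)$.

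In both regions, let $v=(\phi,P)=\mathcal R_\tau(\lambda)f$. Away from $Z$, Proposition 6, (2.1) and (3.1) give $\|v\|_\lambda\le C\beta L(\lambda)^{-1/2}$. Put $\rho_0=r_0\min(1,|\lambda|^{-1})$, with $r_0$ small and fixed. By (2.1),
$$\|v\|_{\mathcal X_R}+\sup_{\rho\ge\rho_0}[\phi]_\rho\le C\beta.\tag{3.5}$$

**Step 2: the corners.** We use Widman's hole-filling argument [Wi]. Let $J(\rho)$ be the Dirichlet integral of $\phi$ over $\Omega\cap\{r<\rho\}$. For $\rho\le2r_0$, the hull assumption gives scale-invariant Poincaré and trace inequalities on these sets and on the corresponding annuli. Hence, for $\rho\le\rho_0$ and $\eta$ supported in $r<2\rho$,
$$|f((\eta,0))|+|\lambda|\int_F|\phi\eta|+|V(v)\cdot N\eta|\le C\beta(\rho/\rho_0)^{1/2}\|\nabla\eta\|_{L^2}.$$
For $f=-2ih_{j,\lambda}$ we used $\int|\eta|/r\le C\rho\|\nabla\eta\|_{L^2}$.

Test the equation for $v$ with $\eta=\kappa\,\overline{(\phi-c)}$. Here $\kappa$ cuts off between $\rho$ and $2\rho$, and $c$ is the mean of $\phi$ on that annulus. Since $J\le C\beta^2$, we get
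$$J(\rho)\le C\big(J(2\rho)-J(\rho)\big)+C\beta^2(\rho/\rho_0)^{1/2}.$$
Add $CJ(\rho)$ to both sides and iterate. This gives $J(\rho)\le C\beta^2(\rho/\rho_0)^\gamma$ for some $\gamma>0$. Summing the differences of dyadic means, we obtain
$$\sup_{\rho>0}\,[\phi]_\rho\le C\beta.\tag{3.6}$$
By Proposition 7 and the maximum principle, (3.6) also holds near $Z$. So do the bounds in (3.5) for $\phi|_{\Omega_0}$ and $P$.

**Step 3: the free surface.** By (3.1) and (3.6), the function $c=c_l$ in (3.2) is holomorphic in $k\in\Sigma$ and in $\lambda$, with $|c|\le C\beta$. For $\operatorname{Im}\lambda>0$,
$$\psi_l(\xi)=\frac2\pi\int_0^\infty\frac{c(k,\lambda)}{k-\lambda}\sin k\xi\,dk .$$
Split the sine into exponentials and rotate the contours to $\gamma_\pm=e^{\pm3i\delta/4}\mathbb R_+$, using Jordan's lemma. For $\lambda\in\Sigma'$ this gives $\psi_l=2c(\lambda,\lambda)e^{i\lambda\xi}+w$, where
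$$w=\frac1{\pi i}\Big(\int_{\gamma_+}\frac{c\,e^{ik\xi}}{k-\lambda}\,dk-\int_{\gamma_-}\frac{c\,e^{-ik\xi}}{k-\lambda}\,dk\Big).$$
This expression is holomorphic across the real axis.

We claim that $|w|\le C\beta$. On $\gamma_\pm$ we have $|k-\lambda|\ge C^{-1}(|k|+|\lambda|)$, which proves the claim if $|\lambda|\xi\ge\frac12$. Otherwise we perform three operations, each at a cost $O(\beta)$: discard $|k|>1/\xi$, replace the exponentials by 1, and close the contour along $|k|=1/\xi$. What remains is a residue, which is $O(\beta)$. Adding the trace of $E^0$ proves 1.

**Step 4: the sectors.** For $\operatorname{Im}\lambda>0$, subtract $2c(\lambda,\lambda)e^{\lambda y+i\lambda\xi}$ from the potential of $\mathcal R(\lambda)f$ in $S_l(2\alpha)$. The difference is harmonic and has finite energy. Its trace on $F_l$ is $w$. Its trace on $\vartheta=2\alpha$ is $O(\beta)$, by (3.6) and the mean value property.

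In the strip $(\sigma,\vartheta)\in\mathbb R\times(0,2\alpha)$, the weak maximum principle shows that the difference is bounded. It is therefore the Poisson integral of its two traces. Both traces continue holomorphically to $\Sigma'$ with the bound $C\beta$, so the difference does too.

This continues $E_j$ to $\Sigma'$, and proves 2 and 3 for the $L^2(\Omega_{2R})$ and $L^2(F_{2R})$ norms and for $P$ and $V$.

To pass to $H^1$, write $E_j=(\phi,P)$. Take a radial cutoff $\kappa$, equal to 1 on $\Omega_R$ and supported in the disc of radius $2R$. For $\operatorname{Im}\lambda>0$ and $\eta\in H^1(\Omega)$,
$$\int_\Omega\nabla(\kappa\phi)\cdot\nabla\eta=\lambda\int_F\kappa\psi\eta+V\cdot N\eta+\int_\Omega\phi\,(2\nabla\kappa\cdot\nabla\eta+\eta\Delta\kappa).$$
By the Riesz theorem, $\kappa\phi\in H^1(\Omega)$ is the image of $(\phi,\lambda\psi,V)\in L^2(\Omega_{2R})\times L^2(F_{2R})\times\mathbb C^d$ under a fixed bounded linear map. This map sends $(1,0,0)$ to $\kappa$. The continuation and the bounds in $\mathcal X_R$ follow. ∎

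### 3.3 The eigenfunction expansion

Polarizing (3.3) gives a partial isometry
$$\mathcal F:\mathcal H\to L^2(\mathbb R_+,d\lambda/2\pi;\mathbb C^2)$$
with initial space $\Pi\mathcal H$, which turns $A$ into multiplication by $\lambda$. Its extension to $\mathcal V'$ satisfies $(\mathcal Ff)_j=f(E_j)$ for $f\in\mathcal Y'$.

By duality, for $\gamma\in C_c((0,\infty);\mathbb C^2)$ we have $\overline{\mathcal F^*\gamma}=\frac1{2\pi}\sum_j\int\bar\gamma_jE_j\,d\lambda$ in $\mathcal Y$. Both potentials are harmonic in $\Omega$, so the equality holds in $\mathcal X_R$. Hence $(\mathcal Ff)_j=f(E_j)$ for all $f\in\mathcal X_R'$.

Thus, for $f,\ell\in\mathcal X_R'$ and bounded $\Phi$ with compact support,
$$\ell(\Phi(A)\Pi f)=\int_0^\infty\Phi\,\varrho_{f,\ell}\,d\lambda,\qquad\varrho_{f,\ell}(\lambda)=\frac1{2\pi}\sum_jf(E_j(\lambda))\,\ell\big(\overline{E_j(\bar\lambda)}\big).\tag{3.7}$$
It extends by approximation to the multipliers used below.

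By Proposition 8, $\varrho_{f,\ell}$ is holomorphic in $\Sigma'$. For $f$ and $\ell$ of norm at most one,
$$|\varrho_{f,\ell}|\le C(1+|\lambda|)^2e^{4R|\operatorname{Im}\lambda|},\qquad\varrho_{f,\ell}=\frac{f(e)\ell(e)}\pi+O(|\lambda|L(\lambda))\quad(\lambda\to0).\tag{3.8}$$
If $f$ and $\ell$ depend only on $P$, then $\varrho_{f,\ell}$ is bounded in $\Sigma'$.

## 4. Decay

### 4.1 Proof of Theorem 1

The spectral statements are in Proposition 7.

By (3.7), Proposition 8(1) and a partition of unity between the two regions, the kernel of $e^{it\sqrt A}\varphi(A/k)\Pi$ on $F\times F$ is a sum of a bounded number of integrals
$$\int e^{i(t\sqrt\lambda+\nu\lambda)}\mathsf a(\lambda)\,d\lambda,\qquad \nu\in\mathbb R .$$
Each amplitude $\mathsf a$ is supported where $\lambda\asymp k$. Cauchy's estimate gives $|\mathsf a'|\le C/k$, uniformly in both points of $F$. The second derivative of the phase has size $|t|k^{-3/2}$. Van der Corput's lemma therefore bounds the kernel by $Ck^{3/4}|t|^{-1/2}$.

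The Strichartz estimate follows by the $TT^*$ argument, since convolution with $|t|^{-1/2}$ maps $L^{4/3}(\mathbb R)$ to $L^4(\mathbb R)$. ∎

### 4.2 Proof of Theorem 2

**Lemma 9.** *Let $f$ be holomorphic in a sector around $\mathbb R_+$ and integrable on $\mathbb R_+$. Suppose that*
$$|f(\omega)|\le(1+|\omega|)^{n_0}e^{T|\operatorname{Im}\omega^2|},\qquad |f(\omega)-c\,\omega^p|\le|\omega|^{p+2}L(\omega)\quad(|\omega|\le1),$$
*where $p\ge0$ is an integer. If $t\ge2$, $b\ge1$ and $8Tb\le t$, then*
$$\Big|\int_0^\infty e^{\pm it\omega}f\,d\omega-c\,p!\,(\pm i/t)^{p+1}\Big|\le Ct^{-p-3}\log t+\int_b^\infty|f|\,d\omega,$$
*with $C$ independent of $b$.*

*Proof.* Take the upper sign and write $\omega=\omega_1+i\omega_2$. Let $0\le\kappa\le1$ equal 1 on $[0,b]$, vanish beyond $2b$, and satisfy $|\kappa^{(l)}|\le C_lb^{-l}$. Inserting $\kappa$ changes the integral by at most $\int_b^\infty|f|$.

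Use the almost analytic extension
$$\tilde\kappa=\sum_{l\le n}\kappa^{(l)}(\omega_1)(i\omega_2)^l/l!,\qquad|\bar\partial\tilde\kappa|\le Cb^{-n-1}\omega_2^n\,1_{[b,2b]}(\omega_1).$$
Move the contour by Stokes' theorem to a fixed ray in the upper half of the sector. On the support of $\tilde\kappa$ we have $T\operatorname{Im}\omega^2\le t\omega_2/2$. The area term is therefore $O(b^{n_0-n}t^{-n-1})$, which is negligible for large $n$.

On the ray, the part $|\omega|>1$ is exponentially small in $t$. The part $|\omega|\le1$ gives the stated main term and error. ∎

For $\ell\in\mathcal X_R'$ of norm one, (3.7) gives
$$\ell(\Pi u(t))=\int_0^\infty\big(2\omega\cos(t\omega)\,\varrho_{u_0,\ell}(\omega^2)+2\sin(t\omega)\,\varrho_{u_1,\ell}(\omega^2)\big)\,d\omega.\tag{4.1}$$
For large $t$, apply Lemma 9 and (3.8) with $T=4R$, $b=t/(8T)$ and $p=1,0$. The main term is $\Theta(t)\ell(e)$.

Since $(1+\lambda)^{-1/2}\mathcal F\bar\ell$ is bounded in $L^2$, the tails are at most
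$$C\|\lambda^{1/2}\mathcal Fu_0\|_{L^2(\lambda>b^2)}+C\|\mathcal Fu_1\|_{L^2(\lambda>b^2)}\le C\mathcal N_st^{-s}.$$
For fixed data they are $o(t^{-s})$.

For $\dot u$, take $\ell\in L^2(F_R)\times\operatorname{Ran}K$, differentiate (4.1), and use $p=2,1$. Now $\mathcal F\bar\ell\in L^2$, so the tails obey the same bound. Bounded times are covered by well-posedness. This proves both estimates.

Since $\nabla1=0$ and $V(e)=0$, the term $\Theta e$ carries no kinetic energy. The bound on $\mathcal E_R$ and the limit of $t^4\mathcal E_R$ follow.

It remains to prove optimality for $s\le1$. For large $k$, let $w=\kappa_1(x)\kappa_2(y)e^{k(y+ix)}$. Here $0\ne\kappa_1\in C_c^\infty(F_R)$, $\kappa_2=1$ near $0$, and the support of $w$ avoids $\overline B$. Let $f=(w|_F,0)$. Then
$$|b_k((w,0),u')|=\Big|\int_\Omega\phi'\Delta w\Big|\le Ck\int_{\operatorname{supp}w}e^{ky}|\phi'|\le Ck^{-1/2}\|u'\|_k .$$
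Hence $\|(\sqrt A-\sqrt k)f\|\le\|(A+k)^{-1/2}(A-k)f\|\le Ck^{-1/2}$.

For the data $(u_0,u_1)=(0,f)$ we have $\mathcal N_s\le Ck^{s/2}$ and
$$\dot u(t)=\cos(t\sqrt k)f+O(tk^{-1/2}).$$
Also $(1-\Pi)f\to0$, because $f\rightharpoonup0$ and $1-\Pi$ has finite rank. Choose $t$ close to a small multiple of $\sqrt k$, with $\cos(t\sqrt k)=1$. Then $\mathcal E_R(t)\ge c\ge c'\mathcal N_s^2t^{-2s}$. ∎

### 4.3 Proof of Theorem 3

**(b)** The data, and the functionals that observe $\dot P$, depend only on the body component. So Lemma 9 applies with $T=0$, and we may let $b\to\infty$. For the solution $\Pi u$ this gives
$$KX=-\dot P=-\Theta'(t)Ke_2+O(t^{-4}\log t).$$
By (1.4), $\langle u_1,e\rangle=-2ah$ and $\langle u_0,e\rangle=P_2(0)$. This is the stated expansion. The remaining part $(1-\Pi)u$ is a finite sum of harmonic oscillations.

**(a)** Absolute continuity and the Riemann–Lebesgue lemma show that $A^{1/2}u$ and $\dot u$ tend weakly to zero. The functional $V(u)$ is bounded by $Cq[u]^{1/2}$. Hence $V\to0$ and $KX\to0$.

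Let $\phi_*$ be the harmonic function of finite energy with $\partial_n\phi_*=n_x$ on $\Gamma$ and $\partial_y\phi_*=0$ on $F$. It exists because $\int_\Gamma n_x=0$. By even reflection across $F$, we can normalize it so that $\phi_*=O(1/|z|)$. Put
$$m_*=m+\int_\Omega|\nabla\phi_*|^2,\qquad u_*=(\phi_*,\ Me_1+N\phi_*-m_*e_1)\in\mathcal W .$$
The uniform drift mentioned in §1.3 is the solution $X=te_1$, $\phi=\phi_*$, $\zeta=0$, whose horizontal impulse is $m_*$.

Since $P_1=0$,
$$q(u,u_*)=(N\phi)_1+(m-m_*)V_1=-m_*V_1 .$$
So $m_*X_1-\langle\dot u,u_*\rangle$ is conserved, and
$$X_1(t)\to X_\infty=X_1(0)-\langle u_1,u_*\rangle/m_*.\tag{4.2}$$
This completes the proof. ∎

## 5. John's uniqueness problem

### 5.1 Proof of Theorem 4(a)

We may take the mode to be real. Green's formula and (1.2) give the equipartition identity
$$\mathcal K:=\int_\Omega|\nabla\phi|^2+MV\cdot V=\lambda\int_F\psi^2+\lambda^{-1}KV\cdot V.\tag{5.1}$$
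The cutoff error at infinity vanishes by the Poincaré inequality with a trace term on large half-annuli.

Following John, let $J(x)=\int_{-\infty}^0e^{\lambda y}\phi\,dy$ for $x\in F$. Then $\lambda J=\psi-\int e^{\lambda y}\phi_y\,dy$, so $J\in L^2(F)$. Testing with $\kappa(x)e^{\lambda y}$, where $\kappa\in C_c^\infty(F)$, gives $\Delta J+\lambda^2J=0$. Since $F$ has no bounded component, $J=0$. This is elementary in dimension 2, and in dimension 3 it follows from Rellich's theorem and unique continuation. Cauchy–Schwarz now gives
$$\lambda\int_F\psi^2\le\frac12\int_{F\times\mathbb R_-}\phi_y^2.\tag{5.2}$$

The new step is the same inequality for the body. If $\varpi_V=0$, its vertical velocity is a constant $v$, and $KV\cdot V=|D|v^2$. Let $w=\phi_y$ in $\Omega$ and $w=v$ in $B$.

Test with $\kappa(x)e^{\lambda y}$, where now $\kappa=1$ near $\overline D$. The terms over $F$ cancel because $J=0$. By (1.3), what remains is
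$$|D|\,v=\lambda\int_{D\times\mathbb R_-}e^{\lambda y}w .$$
Cauchy–Schwarz gives
$$\lambda^{-1}KV\cdot V\le\frac12\int_{D\times\mathbb R_-}w^2 .$$
By Archimedes' law, $\int_Bw^2=mv^2\le MV\cdot V$. Together with (5.1) and (5.2), this yields $\mathcal K\le\frac12\mathcal K$. So the mode is zero. ∎

### 5.2 Proof of Theorem 4(b)

The spaces $\mathcal W$ and $\mathcal H$ do not depend on $I$. Neither does the functional $\Lambda(u)=(P-N\phi)_3$, which equals $IV_3$. With superscripts indicating the moment of inertia,
$$b^I_\lambda-b^{I'}_\lambda=(1/I-1/I')\,\Lambda\otimes\Lambda.\tag{5.3}$$
By (a), $\Lambda(u)\neq0$ for every trapped mode $u$. Evaluating (5.3) on two modes of the same frequency shows that each $\lambda$ is an eigenvalue for at most one moment of inertia.

By (5.1) and (5.2), eigenvalues satisfy John's bound $\lambda\le\|K\|/\min(m,I)$. It therefore suffices to show that the set of all eigenvalues, over all moments of inertia, is finite in each bounded interval.

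Fix a reference value $I$, with operator $A$ and scattering states $E_j$. It has finitely many eigenvalues. Let $u'$ be a mode for $I'\ne I$, with eigenvalue $\lambda'$. By (5.3), its data satisfy $(A-\lambda')u'=c\Lambda$ in $\mathcal V'$, with $c\ne0$. Hence
$$c\,\Lambda(E_+(\lambda))=(\lambda-\lambda')(\mathcal Fu')_+(\lambda).$$
Since $\mathcal Fu'\in L^2$, the analytic function $\Lambda(E_+)$ vanishes at $\lambda'$. It remains to show that this function has no small positive zeros.

In (3.4) choose $P^0=e^{i\lambda a}(Ke_2-i\lambda\mu e_3)$. By (1.4),
$$V^0=\lambda(-i,1,0)+O(\lambda^2),\qquad \nabla p_+=\lambda(-i,1)+O(\lambda^2)\ \text{on }\Gamma .$$
Test vectors have $P'_1=0$, so the source in (3.4) is now $O(\lambda^2)$. Proposition 6 and (2.1) give $P(E_+)=P^0+O(\lambda^2L(\lambda))$.

The scattering states satisfy $KV=\lambda P$, and $K(e_3+x_Ge_2)=\mu e_3$. Therefore
$$V_3(E_+(\lambda))=-i\lambda^2+O(\lambda^3L(\lambda)).$$
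This is nonzero for small $\lambda>0$. ∎

### 5.3 Proof of Theorem 4(c)

We use a wave-free potential of the kind introduced by Ursell [U1]. As in McIver's inverse method [M], we fit the body to the potential.

Let $\nu\in\{2,3\}$ be the dimension. Write $z=(x,y)$, with $x=x_1$ or $x=(x_1,x_2)$. For small $\epsilon>0$, put
$$w=\frac{x_1y}{|z|^{\nu+2}},\qquad\phi=-\epsilon(\partial_y+\lambda)w,\qquad\mathbf v=(1-y)e_{x_1}+x_1e_y .$$
The function $w$ is harmonic away from $0$ and odd in $y$. So on $\{y=0\}$ we have $\phi_y=\lambda\phi$ and $\psi=-\epsilon x_1|x|^{-\nu-2}$. At infinity, $\phi=O(|z|^{-\nu})$ and $\nabla\phi=O(|z|^{-\nu-1})$. The field $\mathbf v$ is a unit roll about a horizontal axis at height 1.

**The hull.** We need a body whose wetted surface is tangent to $\mathbf v-\nabla\phi$.

For $\nu=2$, with $z=x+iy$, take the oval near $|z-i|=\sqrt2$ given by
$$\tfrac12|z-i|^2-\epsilon\operatorname{Im}\Big(z^{-3}+\frac{i\lambda}2z^{-2}\Big)=1 .$$
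The left side is a stream function of $\nabla\phi-\mathbf v$, and it is even in $x$.

For $\nu=3$, start from the spheroid $x_1^2+(y-1)^2+x_2^2/4=2$, which is tangent to $\mathbf v$. Move its keel arc $\{x_1=0,\ y\le\frac12\}$ along the flow of $\mathbf v-\nabla\phi$ for times in $[-\pi/2,\pi/2]$. This produces a normal graph, of size $O(\epsilon)$ in $C^2$, over the part $\{y\le\frac14\}$ of the spheroid. The graph is symmetric in $x_2$, because that reflection preserves the field. It is symmetric in $x_1$, because that reflection reverses the field. Cut off the graph function symmetrically above the water to obtain a closed surface.

In both cases, for small $\epsilon$, the body is smooth, symmetric and strictly convex, and it contains $0$ in its interior. Its exterior normal points strictly downward on $\overline\Gamma$, so John's condition holds. By construction, $\partial_n\phi=\mathbf v\cdot n$ on $\Gamma$.

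**The centre of mass.** Give the body mass $m=|B|$ and a symmetric density. By symmetry, only the sway and roll components of the second equation in (1.2) are nontrivial. Relative to $G$, the motion $\mathbf v$ has sway velocity $1-y_G$ and roll velocity 1. The two equations are
$$m(1-y_G)+\int_\Gamma\phi\,n_{x_1}=0,\qquad\lambda(I+N_{\rm roll}\phi)=\mu,\tag{5.4}$$
where $\mu=\int_Dx_1^2+m(y_B-y_G)$. Define $y_G=1+O(\epsilon)$ by the first equation, and then $I$ by the second. We must check that the equilibrium is stable and that $I$ comes from a positive density.

**Stability.** Apply Green's formula to $\phi$ and $x_1$ in $\Omega$. There is no contribution from infinity. By (1.3) and (5.4),
$$0=\int_\Gamma(x_1\,\mathbf v\cdot n-\phi\,n_{x_1})+\lambda\int_Fx_1\psi=\mu+\lambda\int_Fx_1\psi .$$
Hence
$$\mu=\lambda\epsilon\,c_F>0,\qquad c_F=\int_F\frac{x_1^2}{|x|^{\nu+2}}\,dx ,$$
and $c_F$ has a positive limit as $\epsilon\to0$.

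For $\nu=3$, the stiffness about the other horizontal axis is $\mu+\int_D(x_2^2-x_1^2)$. It is positive because $D$ is close to the ellipse $x_1^2+x_2^2/4<1$. The matrix $K$ is diagonal by symmetry, so the equilibrium is stable.

**The density.** Green's formula and (5.4) give
$$N_{\rm roll}\phi=\int_\Omega|\nabla\phi|^2-\lambda\int_F\psi^2+m(1-y_G)^2=O(\epsilon^2).$$
Therefore $I=\epsilon c_F+O(\epsilon^2)>0$.

Take as density the constant $\epsilon^2$ plus a smooth radial bump. Choose the mass of the bump to make the total mass $m$. Choose its centre on the vertical axis to place the centre of mass at $G$. As the radius of the bump tends to zero, the roll inertia tends to a value $O(\epsilon^2)$, and it grows quadratically with the radius. A radius of order $\sqrt\epsilon$ therefore gives exactly $I$, and such a bump lies inside the body.

All the equations in (1.2) now hold, so $\phi$ and the rigid motion $\mathbf v$ form a trapped mode. ∎

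## References

[AC] J. Aguilar, J.-M. Combes, A class of analytic perturbations for one-body Schrödinger Hamiltonians, *Comm. Math. Phys.* 22 (1971).

[Be] J. T. Beale, Eigenfunction expansions for objects floating in an open sea, *Comm. Pure Appl. Math.* 30 (1977).

[BFP] A.-S. Bonnet-Ben Dhia, L. M. Faria, C. Pérez-Arancibia, A complex-scaled boundary integral equation for time-harmonic water waves, *SIAM J. Appl. Math.* 84 (2024).

[C] G. D. Crapper, The decay of free motion of a floating body: force coefficients at large complex frequencies, *J. Fluid Mech.* (1968).

[EP] D. V. Evans, R. Porter, Wave-free motions of isolated bodies and the existence of motion trapped modes, *J. Fluid Mech.* 584 (2007).

[HL] C. Hazard, F. Loret, Generalized eigenfunction expansions for conservative scattering problems with an application to water waves, *Proc. Roy. Soc. Edinburgh A* 137 (2007).

[J] F. John, On the motion of floating bodies I, II, *Comm. Pure Appl. Math.* 2 (1949), 3 (1950).

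[K] N. Kuznetsov, Two-dimensional water waves in the presence of a freely floating body: conditions for the absence of trapped modes, arXiv:1503.02194.

[KL] J. Kotik, J. Lurye, Some topics in the theory of coupled ship motions, *Proc. 5th Symposium on Naval Hydrodynamics* (1964).

[KM] N. Kuznetsov, O. Motygin, On the coupled time-harmonic motion of deep water and a freely floating body: trapped modes and uniqueness theorems, *J. Fluid Mech.* 703 (2012).

[LP] D. Lannes, M. O. Paulsen, The F. John model and Cummins' equations for freely floating objects, arXiv:2511.16826.

[M] M. McIver, An example of non-uniqueness in the two-dimensional linear water wave problem, *J. Fluid Mech.* 315 (1996).

[MM] P. McIver, M. McIver, Trapped modes in the water-wave problem for a freely floating structure, *J. Fluid Mech.* 558 (2006).

[MOT] D. Maity, V. Ocqueteau, M. Tucsnak, Scattering of water waves in presence of a partially immersed obstacle, arXiv:2611.14215.

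[U1] F. Ursell, On the heaving motion of a circular cylinder on the surface of a fluid, *Quart. J. Mech. Appl. Math.* 2 (1949).

[U2] F. Ursell, The decay of the free motion of a floating body, *J. Fluid Mech.* 19 (1964).

[We] C. F. Weber, *The existence and decay of water waves in the presence of a fixed obstacle*, thesis, New York University (1976).

[Wi] K.-O. Widman, Hölder continuity of solutions of elliptic systems, *Manuscripta Math.* 5 (1971).
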